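\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sh}{\mathcal S}
\newcommand{\Tr}{\mathsf T}
\newcommand{\De}{D_{\mathrm e}}
\newcommand{\dr}{\,\d\mathsf r}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\setlist[enumerate]{wide,label=\textnormal{(\arabic*)}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title[Compressible Euler limit for large solutions]{Compressible Euler limit for large solutions of the hard-sphere Boltzmann equation}
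\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the hard-sphere Boltzmann equation in the torus $\T^3$ with data of arbitrary size. We first prove that the $L\log^qL$ norm, $q>3$, is propagated uniformly in time and in the Knudsen number. We then derive the full compressible Euler system, for as long as its solution is $C^1$, from data that are bounded in this norm and converge in relative entropy at an arbitrary rate. We also obtain the acoustic limit for every vanishing amplitude. The results hold for global renormalized solutions that we construct, and for all classical solutions with polynomial decay. No bound uniform in the Knudsen number is assumed at positive times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One part of Hilbert's sixth problem is to derive fluid mechanics from the Boltzmann equation. For incompressible flows there are two kinds of answer. Solutions near a Maxwellian converge strongly to solutions of the Navier--Stokes--Fourier system, as Cao and Carrapatoso \cite{CC} proved even without angular cutoff. Large renormalized solutions converge to Leray solutions \cite{GSR}. Both answers rest on estimates that are uniform in the Knudsen number.

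For the compressible Euler system only perturbative answers have been available. The uniform bounds known for large solutions concern mass, energy and entropy, and they control neither the energy flux nor the entropy flux. We prove a further uniform bound for hard spheres and use it to take the limit. The equations are presented below and the results in Section~\ref{sec:results}.

\subsection{The Boltzmann equation}
The unknown $F(t,x,v)\ge0$, with $x\in\T^3$ and $v\in\R^3$, satisfies
\begin{equation}\label{eq:B}
\Tr F=\eps^{-1}Q(F),\qquad \Tr=\partial_t+v\cdot\nabla_x,\qquad Q(F)=Q^+(F)-\nu F,
\end{equation}
where $\eps>0$ is the Knudsen number and
\[
Q^+(F)=\iint|v-v_*|F'F'_*\,\d\sigma\,\d v_*,\qquad \nu=\int|v-v_*|F_*\,\d v_* .
\]
Here $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$, and $\d\sigma$ is the uniform probability on the sphere. We write $\d\lambda=|v-v_*|\,\d\sigma\,\d v_*\,\d v$. The entropy production and the relative entropy are
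\[
\De=\frac14\int(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,\d\lambda,\qquad
\HH(F|M)=\iint\Big(F\log\frac FM-F+M\Big)\d v\,\d x .
\]
The Maxwellians are $M_{\rho,u,\theta}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$, and $\mu=M_{1,0,1}$.

\subsection{The Euler and acoustic systems}
With $D_t=\partial_t+u\cdot\nabla$, the Euler system of a monatomic gas reads
\begin{equation}\label{eq:E}
D_t\rho+\rho\Div u=0,\qquad \rho D_tu+\nabla(\rho\theta)=0,\qquad D_t\theta+\tfrac23\theta\Div u=0 .
\end{equation}
Its linearization at $(1,0,1)$ is the acoustic system
\begin{equation}\label{eq:A}
\partial_t\rho+\Div u=0,\qquad \partial_tu+\nabla(\rho+\theta)=0,\qquad \partial_t\theta+\tfrac23\Div u=0 .
\end{equation}

\section{Main results}\label{sec:results}

We first fix the class of solutions. Let $\mathsf m=n\la v\ra^{-8}$ with $n>0$. A \emph{truncated solution} is a mild solution of
\begin{equation}\label{eq:trunc}
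\Tr F=\eps^{-1}Q(F)-\mathsf s,\qquad 0\le F\le2\mathsf m,\qquad \mathsf s\ge0,\qquad \mathsf s=0\ \text{ where }F<\mathsf m,
\end{equation}
with $\la v\ra^7\mathsf s$ bounded. We call $F$ an \emph{admissible solution} of \eqref{eq:B} with datum $F_0$ if, along a sequence $n\to\infty$, there are truncated solutions $F_n$ with data $\min(F_0,\mathsf m)$ such that $F_n(t)\rightharpoonup F(t)$ in $L^1$ for every $t$. Any classical or mild solution with $\la v\ra^8F$ bounded is admissible, by taking $F_n=F$. This bound may depend on $\eps$ in any way.

\subsection{Propagation of higher integrability}

\begin{theo}[Uniform $L\log^qL$ bound]\label{theo:bound}
Let $\eps>0$ and $\HH(F_0|\mu)<\infty$. There is a global admissible solution with datum $F_0$, and it is a renormalized solution in the sense of DiPerna and Lions. For every $q>3$, every admissible solution satisfies
\[
\sup_{t}\iint F(t)\log^q(e+F(t))\le C_q\Big(\iint F_0\log^q(e+F_0)+\HH(F_0|\mu)\Big),
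\]
where $C_q$ depends only on $q$.
\end{theo}

The large-data theory \cite{DL,Lions} is built on the $L\log L$ bound given by the H-theorem. I am not aware of an earlier stronger bound of this kind for large solutions in three space dimensions.

The mechanism can be seen on the Navier--Stokes--Fourier system with the hard-sphere conductivity $\kappa\sqrt\theta$. Let $\ell=\log(\rho\theta^{-3/2})$. The generalized entropies of Harten \cite{Harten} satisfy
\[
\frac{\d}{\d t}\int\rho\psi(\ell)\le\kappa\int\sqrt\theta\,\big(\psi''\nabla\ell\cdot\nabla\log\theta-\psi'|\nabla\log\theta|^2\big),
\]
and the first term has no sign. Now differentiate $\int\psi''(\ell)\theta^{-1/2}\Div u$. As in Raychaudhuri's equation \cite{Ray}, the vorticity appears with a definite sign. Up to lower order and boundary terms, one finds
\[
\iint\sqrt\theta\,\psi'''|\nabla\ell|^2\le\frac12\iint\sqrt\theta\,\psi''\nabla\ell\cdot\nabla\log\theta .
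\]
For $\psi=\ell^q$ the unsigned term is therefore at most $\frac{q-1}{2(q-2)}$ times the dissipative one. This ratio is below $1$ when $q>3$.

A large solution need not look like a fluid, since it may contain vacuum, beams and dense droplets at all scales. Most of the proof shows that these structures are paid for by entropy production. The remaining collisions take place near exact Maxwellian solutions, where the computation above can be done. Using transport to control what collisions leave undamped is in the spirit of \cite{DV}, but no regularity or lower bound is available here.

\subsection{Compressible Euler limit}

\begin{theo}[Euler limit]\label{theo:euler}
Let $(\rho,u,\theta)\in C^1([0,T]\times\T^3)$ solve \eqref{eq:E} with $\rho,\theta>0$, and let $M=M_{\rho,u,\theta}$. Suppose that, for some $q>3$,
\begin{equation}\label{eq:data}
\sup_\eps\iint F_0^\eps\log^q(e+F_0^\eps)<\infty,
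\end{equation}
and that $\HH(F_0^\eps|M(0))\to0$ as $\eps\to0$. Then all admissible solutions $F^\eps$ with these data satisfy
\[
\lim_{\eps\to0}\ \sup_{0\le t\le T}\HH(F^\eps(t)|M(t))=0 .
\]
\end{theo}

\begin{rem}
In particular $F^\eps\to M$ in $L^\infty(0,T;L^1(\la v\ra^2\d v\,\d x))$. The Euler flow has any amplitude, and the data may be unbounded or contain vacuum. The theorem makes no claim about non-admissible renormalized solutions, for which local conservation laws are not known, nor about other collision kernels.
\end{rem}

The Euler limit was proved for analytic data in \cite{Nishida}, and for solutions close to a Hilbert expansion in \cite{Caflisch,GJJ}. Recent works treat one-dimensional flows with shocks \cite{CKK,GD}. For renormalized solutions it is a long-standing open problem, see \cite[Chapter~6]{SR}. The relative entropy method \cite{Yau} produces a cubic moment that the entropy does not control. For this reason the kinetic energy is modified in \cite{OVY}, and uniform moment bounds are assumed for the BGK model in \cite{Alves}.

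We multiply the relative entropy by the temperature. This device comes from fluid mechanics \cite{FN,BF}. It replaces the cubic moment by the entropy flux $\int vF\log F\,\d v$, which Theorem~\ref{theo:bound} allows us to control.

\subsection{Acoustic limit}

\begin{theo}[Acoustic limit in the optimal scaling]\label{theo:acoustic}
Let $\delta_\eps\to0$ at any rate. Let $F^\eps=\mu(1+\delta_\eps f^\eps)$ be admissible solutions whose data satisfy \eqref{eq:data} and $\HH(F_0^\eps|\mu)\le C\delta_\eps^2$. Suppose that $\int f_0^\eps\,(1,v,\frac13|v|^2-1)\mu\,\d v\to(\rho_0,u_0,\theta_0)$ in distributions. Then, in distributions,
\[
f^\eps\to\rho+u\cdot v+\tfrac12\theta(|v|^2-3),
\]
where $(\rho,u,\theta)$ solves \eqref{eq:A} with datum $(\rho_0,u_0,\theta_0)$.
\end{theo}

For arbitrary renormalized solutions this is known when $\delta_\eps=O(\sqrt\eps)$, see \cite{GL,JLM}. The range $\delta_\eps\to0$ is the one expected formally \cite{Golse}. It had been approached only with classical solutions near a Hilbert expansion \cite{GJJ}.

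\subsection{Organization of the paper}
Section~\ref{sec:coll} contains estimates at a fixed point of space-time, and Section~\ref{sec:lines} contains estimates along free trajectories. Theorem~\ref{theo:bound} is proved in Section~\ref{sec:bound}, and the two limits in Section~\ref{sec:limit}.

\section{Estimates on the collision operator}\label{sec:coll}

Fix $q>3$ and $\alpha=1/10$. For $j>0$, let $U_j$ be smooth with $U_j'>0$, equal to $e^{\alpha\ell}$ for $\ell\le0$ and to $\ell^j$ for $\ell\ge2$. Let $\psi'''=U_{q-3}$, with $\psi$ vanishing at $-\infty$, and set
\[
W=\psi',\qquad U=U_{q-3/2},\qquad V_1=U_{q-5/2},\qquad V\in\{\psi'',V_1\}.
\]
Each of these weights $\varpi$ satisfies $\varpi(\ell+s)\lesssim e^{\alpha s}\varpi(\ell)$ for $s\ge0$. Moreover
\begin{equation}\label{eq:weights}
V'\lesssim V\lesssim U,\qquad \frac{V_1^2}{V_1'}\lesssim U,\qquad \lim_{\ell\to\infty}\frac{(\psi'')^2}{\psi'''W}=\frac{q-1}{q-2}<2 .
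\end{equation}

The \emph{level} of a particle is $\log F(v)$, and the level of a Maxwellian is that of its peak. We often change units, but \emph{weights are always evaluated at levels computed in the original units}. Let $m$ be the largest of the four levels in a collision, and let $\mathsf d=(\sqrt{F'F'_*}-\sqrt{FF_*})^2$. Define
\begin{gather*}
R=\int\nu F,\qquad R_\varpi=\int\nu F\varpi,\qquad P=\int Q(F)\psi,\\
D=\int\mathsf d\,\d\lambda\le\De,\qquad D_\varpi=\int\mathsf d\,\varpi(m)\,\d\lambda .
\end{gather*}
If $R>0$, a change of units gives $\int F=1$, $\int vF=0$ and $R=1$. We then call $F$ \emph{normalized}, and denote by $L$ the level of the value $F=1$. In these units $\max(|v|,\frac12)\le\nu\le1+|v|$. We write $\|f\|_*=\|\la v\ra^{1/2}f\|_{L^2}$.

We use the following classical facts \cite{CIP}. The linearized operator $\LL=\nu_\mu-K$ on $L^2(\mu)$ satisfies $\la\LL h,h\ra\gtrsim\|h\|_\nu^2:=\la\nu_\mu h,h\ra$ when $h$ is orthogonal to $1,v,|v|^2$. The gain and loss parts of $K$ are compact. After conjugation by $\sqrt\mu$ their kernels are $O(|v-v'|^{-1}e^{-|v-v'|^2/9})$.

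\subsection{Distance to the Maxwellians}
The link below between hard spheres and Strichartz estimates is known from \cite{Carneiro,BBJP}. The change of variables is that of \cite{ADVW}.

\begin{lem}\label{lem:tools}
\begin{enumerate}
\item Let $\Pi(f,g)=\int f'g'_*\,\d\sigma$. Then $\|\Pi(f,g)\|_{L^2(\lambda)}\lesssim\|f\|_{L^{3/2}}\|g\|_{L^2}$. If $f$ vanishes outside a set $E$ with $|E\cap\{|v|\le r\}|\lesssim1/r$, then $\|\Pi(f,g)\|_{L^2(\lambda)}\lesssim r^{-1/6}\|f\|_*\|g\|_*$.
\item Let $\varpi\ge0$ be any nondecreasing function, $0\le f_1,f_2\le F$, and $f_3=F\varpi\1_E$ for some set $E$. Write $[f,g]=\int fg_*\,\d\lambda$. Then for $j\ge0$
\[
\int f_1f_{2*}(\varpi\1_E)'\,\1_{F'\ge e^jF}\,\d\lambda\lesssim e^{-j/3}\big([f_3,f_2]+[f_1,f_2\varpi]+[f_1,f_3]\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Up to a constant, $\d\lambda$ is the Dirac measure of the conservation laws. Hence $\|\Pi(f,g)\|$ is a multiple of $\|e^{it\Delta}\check f\,e^{it\Delta}\check g\|_{L^2_{t,x}}$. We use the Strichartz estimate in $L^4_tL^3_x$ for $g$. For $f$, interpolating the Strichartz estimate in $L^{8/3}_tL^4_x$ with the trivial $L^\infty$ bound gives $L^{3/2}\to L^4_tL^6_x$.

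For the second claim, use H\"older's inequality on $f\1_{|v|\le r}$. For $f\1_{|v|>r}$, split $g$ at $|v|=\sqrt r$. The first claim treats the inner part, and $\|\Pi(f,g)\|\le\|f\otimes g\|$ treats the outer one.

(2) Let $s=|v'-v_*|/|v-v_*|$ and $s_0=\frac12e^{-j/5}$. Where $s\ge s_0$, use $f_1\le e^{-j}F'$ and the map $v\mapsto v'$, whose Jacobian is $s^2/4$. This gives $e^{-j}s_0^{-3}[f_3,f_2]$. Where $s<s_0$, use $f_{2*}(\varpi\1_E)'\le(f_2\varpi)_*+f_3'$ and the map $v_*\mapsto v'$, whose Jacobian is comparable to $1$. Before and after this change of variables, $\sigma$ lies in a cap of measure $O(s_0^2)$.
\end{proof}

\begin{lem}\label{lem:dist}
For each normalized $F$ there is a Maxwellian $M$, with parameters in a fixed compact set, such that:
\begin{enumerate}
\item $\|\sqrt F-\sqrt M\|_*^2\lesssim D$. For small $D$, $\sqrt F-\sqrt M$ is orthogonal to $(1,v,|v|^2)\sqrt M$.
\item $\int\nu F\,\1_{F\ge r\la v\ra^{-6}}\lesssim\De/\log r$ for all large $r$.
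\item For each weight, $\varpi(L)D+\int\nu F\varpi\min(1,|\log\frac FM|^2)\lesssim D_\varpi$ and $R_\varpi\lesssim\varpi(L)+D_\varpi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only small $D$ matters. Let $D_n\to0$ and $f_n=\sqrt{F_n}\rightharpoonup f$. We have $D_n=2-2\|\Pi(f_n,f_n)\|^2$. If $f=0$, then $f_n\to0$ locally in measure, which contradicts Lemma~\ref{lem:tools}(1). By lower semicontinuity $f'f'_*=ff_*$, so $f^2$ is a Maxwellian.

Put $r_n=f_n-f$. Compactness of the gain part of $K$ gives $\Pi(r_n,f)\to0$. Testing $f_n\otimes f_n-\Pi(f_n,f_n)\to0$ against $r_n\otimes f$ yields $\int f_nr_n\nu_n\to0$, where $\nu_n=|\cdot|*(f_nf)$. Since $\nu_n/\la v\ra$ converges uniformly to a function bounded below, $\|r_n\|_*\to0$.

Now let $M$ minimize $\|\sqrt F-\sqrt M\|_{L^2}$. Then $y=\sqrt F-\sqrt M$ has the stated orthogonality, and $\|y\|_*$ is small. The spectral gap gives $\sqrt D\ge c\|y\|_*-C\|y\|_*^2$.

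(2) Let $E$ be the set in question and $f=\sqrt F$. On $E$ we have $F\gtrsim rM$, so $\int_E\nu F\lesssim D$. Also $\Pi(f,f)=\sqrt{MM_*}+O(\sqrt D)$ in $L^2(\lambda)$. Lemma~\ref{lem:tools}(1), with $r^{1/7}$ in place of $r$, then gives
\[
\int\1_E\sqrt{FF_*F'F'_*}\,\d\lambda=\la\Pi(f\1_E,f),\Pi(f,f)\ra\lesssim r^{-c}D .
\]
So the collisions with $F'F'_*\ge r^{-c}FF_*$ contribute $O(r^{-c/2}D)$ to $\int_E\nu F$. The others contribute $O(\De/\log r)$.

(3) Let $E=\{F\le e^{-J}\}$. Collisions with all four velocities in $E$ contribute to $D$ at most $C\int_EF=o_J(1)$. They also contribute at most $CD\|(f+\sqrt M)\1_E\|_*^2\le CD(D+o_J(1))$. For large $J$ one of these bounds is below $D/2$. Hence $\varpi(L)D\lesssim D_\varpi$.

Next let $\varpi^\sharp$ be $\varpi$ above the level $L+J$ and zero below it. We bound $R_{\varpi^\sharp}\le\int FF_*\varpi^\sharp(m)\,\d\lambda$. Collisions with $F'F'_*/FF_*\notin[\frac12,2]$ give $O(D_\varpi)$. Among the others, those whose levels spread over more than $2j+1$ give $Ce^{-j/3}R_{\varpi^\sharp}$, by Lemma~\ref{lem:tools}(2) and symmetry. The rest have four velocities in a set $E_i=\{|\log F-i|\le2j+2\}$ with $i\ge J$. Such collisions have $\lambda$-measure $O(|E_i|^{7/3})$ by Lemma~\ref{lem:tools}(1), and $|E_i|\le C_je^{-i}$. Summing over $i$, and using (1) for the levels just below $L+J$, we obtain
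\[
R_{\varpi^\sharp}\le CD_\varpi+(Ce^{-j/3}+C_je^{-J/3})R_{\varpi^\sharp}+C_J\varpi(L)D .
\]
Taking $j$ and then $J$ large gives $R_{\varpi^\sharp}\lesssim D_\varpi$. The lower levels are covered by (1).
\end{proof}

\subsection{Production of the weighted entropy}

\begin{lem}\label{lem:crude}
We always have $P\le-cD_W+CR_{V_1}$.
\end{lem}

\begin{proof}
Let $a\ge b$ be the incoming levels and $a'\ge b'$ the outgoing ones. Put $s=a+b-a'-b'$ and $\Delta=\psi(a)+\psi(b)-\psi(a')-\psi(b')$. Then
\[
P=-\frac12\int_{s>0}FF_*(1-e^{-s})\Delta\,\d\lambda,\qquad \mathsf d\simeq FF_*\min(1,s)^2\quad\text{for }s>0.
\]
By Lemma~\ref{lem:tools}(2), $\int FF_*V_1(m)\,\d\lambda\lesssim R_{V_1}$. This covers the collisions with $m$ bounded above. For large $m$ let $j=m^{1/10}$. There are four cases.
\begin{itemize}
\item If $a'\le m/2$, then $\Delta\ge W(m)$.
\item If $a'>m/2$ and $a'\ge b+j$, apply Lemma~\ref{lem:tools}(2) on dyadic ranges of $m$. The factor $e^{-j/3}$ beats $\psi(m)$, so these collisions give $O(R_{V_1})$.
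\item If $a'<b+j$ and $b'<a-4j$, then $\Delta\ge4jW(m-5j)-jW(m)\ge W(m)$.
\item Otherwise all levels are within $5j$ of each other, and $\Delta=W(m)s+O(j^2\psi''(m))$. We conclude by Young's inequality, since $j^4(\psi'')^2/W\lesssim V_1$.\qedhere
\end{itemize}
\end{proof}

Near a Maxwellian we need a finer bound. Choose units in which a reference Maxwellian, of level $\ell$, is $\mu$. In the rest of this section $V=\psi''(\ell)$ and $W=W(\ell)$. Set
\[
G=F/\mu,\qquad \bar F=\min(F,100\mu)=\mu(1+h),\qquad F^\sharp=F-\bar F,\qquad \gamma=1-h/99 .
\]
Then $Q(\bar F)=\mu(-\bar\nu h+\mathcal K)$. Here $\bar\nu$ is the collision frequency of $\bar F$, and $\mathcal K$ is $Kh$ plus the quadratic gain term. With $\eta=|v|^2/2$, define
\begin{gather*}
\mathsf B=(\eta-\tfrac52)v,\qquad J=\la h,\mathsf B\ra,\qquad \kappa=\la\mathsf B_1,\LL^{-1}\mathsf B_1\ra,\\
w=\psi(\ell-\eta)-\psi(\ell)+W\eta=\int_0^\eta(\eta-s)\psi''(\ell-s)\,\d s,\qquad
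\Lambda=-\la h,\LL w\ra+10^{-3}\la\nu_\mu w,h^2\ra .
\end{gather*}

\begin{lem}\label{lem:fine}
Let $\delta>0$, and take the Maxwellian of Lemma~\ref{lem:dist} as reference. If $D$ is small enough, then
\[
P\le\Lambda-(1-\delta)W|J|^2/\kappa-c_\delta D_W+C_\delta D .
\]
\end{lem}

\begin{proof}
Measure levels from $\ell$, and put $\widehat W(s)=W(\ell+s_+)$ and $\Xi=W\|h\|_\nu^2+\int\nu F^\sharp\widehat W$. Lemma~\ref{lem:dist} and Lemma~\ref{lem:tools}(2) with $j=0$ give $WD\lesssim\Xi\simeq D_W$. Let $\Theta$ be the value of $\psi$ at $F$ minus its value at $\mu$. Then
\[
P=\int Q(\bar F)w+\int Q(\bar F)\Theta-\int F^\sharp\,\frac{F_*+\bar F_*}2\,\Delta\,\d\lambda .
\]
The first term is $-\la h,\LL w\ra+O(V\|h\|_\nu^2)$. The estimates below bound the other two from above by $C\Xi$. It therefore suffices to consider a sequence with $D\to0$ and $\Xi/D\to\infty$, along which either $\ell\to\infty$ or $\ell$ is bounded above.

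\emph{Step 1: the last term.} Call a particle \emph{high} if $G>2$. For a collision with $G(v)>100$, let $j\ge1$ be the least integer such that $a\ge-j$, $G_*\ge e^{-j}$, and every high outgoing particle has level at most $b+j$. Then $a'\le a+2j$. Moreover either $b'\le b+j$, or no outgoing particle is high and $a'+b'\le a+b+j$. In both cases convexity gives
\begin{equation}\label{eq:conv}
-\Delta+c\widehat W(a)\le Cj\widehat W(a').
\end{equation}
The right side has integral $o_{j_0}(1)\Xi$ over $\{j>j_0\}$. Indeed, failure of the third condition is covered by Lemma~\ref{lem:tools}(2) with $E=\{G>2\}$. Failure of the first or second has $\widehat W(a)$-weighted measure $O(e^{-j/4}\Xi)$, because $\int F\1_{F\le e^{-j}}\lesssim e^{-j/4}$, and $\widehat W(a')\lesssim e^{j/5}\widehat W(a)$.

Let $j\le j_0$. We discard three more sets, each of arbitrarily small weighted measure relative to $\Xi$. The first is where $G_*\notin[\frac12,2]$ or $|v_*|>A$. After this, by Carleman's representation, an outgoing velocity has conditional density $O(\la v\ra^{-1}|v-v'|^{-1})$ given $v$. The second is where $|v|\ge A'$ and $a'>-5j_0$. It is small for large $A'$, since the superlevel sets of $F$ have bounded measure. The third is where $|v|<A'$ and an outgoing particle is high. It is small since $D\to0$.

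The remaining collisions have $a'\le1$. Suppose $\ell$ is bounded above. By \eqref{eq:conv}, they satisfy $\Delta\ge c\widehat W(a)$, except for collisions contributing $O(D)=o(\Xi)$. Suppose $\ell\to\infty$. For $|v|\ge A'$ we have $a'\le a-4j_0$, and either $b'\le b+j_0$ or $a'+b'\le a+b-2$. For $|v|<A'$ the last inequality holds, and $a',b',b$ are bounded. In each case $\Delta\ge c\widehat W(a)$ with $c$ independent of $j_0$. So the last term of $P$ is at most $-c\int\nu F^\sharp\widehat W+o(\Xi)$.

\emph{Step 2: the middle term.} Define $\bar\Theta$ like $\Theta$, with $\max(F,s_0\mu)$ in place of $F$, where $s_0>0$ is small. Since $Q^+\ge0$,
\[
\int Q(\bar F)\Theta\le\la-\bar\nu h+\mathcal K,\bar\Theta\ra+Cs_0W\|h\|_\nu^2,\qquad |\bar\Theta|\le C_{s_0}W|\sqrt G-1| .
\]
If $\ell$ is bounded above this is $o(\Xi)$, and the proof is complete. Let $\ell\to\infty$. Then $h\sqrt{W/\Xi}$ and $\bar\Theta/\sqrt{W\Xi}$ have the same weak limit $\hat h$, which is orthogonal to the collision invariants. Compactness gives $\la\mathcal K,\bar\Theta\ra/\Xi\to\la K\hat h,\hat h\ra$.

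We have $h\bar\Theta\ge0$. We also have $h\bar\Theta+wh^2\gtrsim Wh^2$, because $W(\ell-\eta)+w\gtrsim W$. Hence the lower limit of
\[
\Xi^{-1}\Big(\la\bar\nu h,\bar\Theta\ra+10^{-3}\la\nu_\mu w,h^2\ra+c\int\nu F^\sharp\widehat W\Big)
\]
is at least $\max(\|\hat h\|_\nu^2,c)$, with $c$ independent of $s_0$. By the spectral gap, this exceeds $\la K\hat h,\hat h\ra$ by at least $(1-\delta)\la\LL\hat h,\hat h\ra+c_\delta$. Finally $|\la\hat h,\mathsf B\ra|^2\le\kappa\la\LL\hat h,\hat h\ra$, and we take $s_0$ small compared with $c_\delta$.
\end{proof}

\begin{lem}\label{lem:w}
Let $w^\perp$ be $w$ minus its projection on the collision invariants.
\begin{enumerate}
\item $w^\perp\ge0$ outside a fixed ball, and $(\partial_\ell+\partial_\eta)w^\perp=V(\eta-\frac52)+O(V'\la v\ra^2)$.
\item If $\bar\nu\ge\nu_\mu/2$, then $\int w^\perp\gamma\,Q(\bar F)\ge\Lambda-CV\|h\|_\nu^2$.
\item Move the reference by a small amount $s$ from the Maxwellian of Lemma~\ref{lem:dist}. Then $\Lambda$ changes by $O(V(D+s^2))$. For $\varphi$ smooth with polynomially bounded derivatives, $J$ and $\la h,\LL\varphi\ra$ change by $O(D+s^2)$.
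\end{enumerate}
\end{lem}

\begin{proof}
(1) The projection is $a_0+a_1\eta$ with $a_i=O(V)$ and $\partial_\ell a_i=O(V')$. The slope $a_1$ is the mean of $\partial_\eta w=\int_0^\eta\psi''(\ell-s)\,\d s$ under the Gamma law of parameter $5/2$. Thus $a_1=\frac52V+O(V')$, and $\partial_\eta w-a_1\gtrsim V$ for large $\eta$. Finally $(\partial_\ell+\partial_\eta)w=V\eta$.

(2) The left side is $\int wQ(\bar F)+\frac1{99}\la hw^\perp,\bar\nu h-\mathcal K\ra$. Since $w$ increases and $w/\eta^2$ decreases, the kernel bounds for $K$ give $\la|hw^\perp|,|\mathcal K|\ra\lesssim\la V+w,h^2\ra$. For large $|v|$ this is absorbed by the term containing $\bar\nu w$.

(3) In fixed units the derivative of $Mh$ with respect to the reference $M$ is $(100\,\1_{G>100}-1)\partial M$. The functions $\mathsf B$, $\LL w$ and $\LL\varphi$ integrate to zero against $\partial M$. So the derivatives of the three quantities are $O(\|h\|_\nu)=O(\sqrt D+s)$, with a factor $V$ for $\Lambda$.
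\end{proof}

\section{Estimates along free trajectories}\label{sec:lines}

In this section and the next, $F$ is a truncated solution with $\eps=1$ on $[0,T]$, on a torus of any size. No constant depends on $F$, $T$, $n$ or the torus. We write $z=(t,x)$.

Fix a small $\delta$, depending only on $q$. Then fix a small $\eta_0$ such that Lemma~\ref{lem:fine} applies on
\[
\Omega=\{z:\ R>0,\ D\le\eta_0R\}.
\]
For $z\in\Omega$ let $M_z=e^{p_z}$ be the Maxwellian of Lemma~\ref{lem:dist}, and let $\d\mathsf r=\rho^2\sqrt\theta\,\d z$ be computed with its parameters. Collision invariants such as $p_z$ are measured by the norm of their coefficients. Outside $\Omega$ we have $\varpi(L)R+R_\varpi\lesssim D_\varpi$. Errors will be measured by
\[
\DD=\int(D_U+\De)\,\d z+\iint\mathsf s\,U\,\d v\,\d z+\sum_{t=0,T}\iint FU\,\d v\,\d x .
\]

\subsection{Frames and exact Maxwellians}
A point $z_0$ and a Maxwellian $M_{\rho,u,\theta}$ define a \emph{frame}. In this frame the solution becomes
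\[
\rho^{-1}\theta^{3/2}F\Big(t_0+\frac t{\rho\sqrt\theta},\ x_0+\frac{tu}{\rho\sqrt\theta}+\frac x\rho,\ u+\sqrt\theta\,v\Big).
\]
The equation is unchanged and the Maxwellian becomes $\mu$. Frames form a Lie group, which we equip with an invariant distance. The frame of $z\in\Omega$ is that of $(z,M_z)$. We denote by $Z^K(z)$ the set of points of $\Omega$ whose frames are within distance $K$ of it. In a frame, $B_r\subset\R^4$ is the ball of radius $r$ about the origin, and $B=B_1$.

Let $\PP$ be the space of functions $p(z,v)$ that are collision invariants in $v$ and satisfy $\Tr p=0$. As Boltzmann observed, it has dimension $13$, and the coefficients are polynomials of degree at most two in $z$. Where $e^p$ is a Maxwellian, of level $\ell$, expanding $\Tr p=0$ in powers of $v-u$ gives
\[
\nabla\theta=0,\qquad \nabla u=H(t)I+\omega(t)\wedge{},\qquad \dot\theta=-2H\theta,\qquad D_t\ell=0,\qquad D_tu=-\theta\nabla\ell .
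\]
With $k=\dot H+H^2$ it follows that
\begin{equation}\label{eq:jet}
\dot\omega=-2H\omega,\quad \dot k=-4Hk,\quad \theta\nabla^2\ell=(|\omega|^2-k)I-\omega\otimes\omega,\quad \theta(1/\theta)''=2(H^2+k).
\end{equation}
Put $\zeta=\nabla\ell$. The \emph{jet} of $p$ at $z$ is $\xi=(H,k,\omega,\zeta)\in\R^8$, computed in the frame of $(z,e^{p(z)})$. It determines $p$ in that frame.

Free trajectories are called \emph{lines} and are measured by $\d x\,\d v$. The \emph{depth} of a subset of a line is $\int\nu\,\d t$, which does not depend on the frame. Fix a small $c_0>0$ and a large $N_0$, both absolute. Set
\[
\mathsf e=\iint\mathsf d\,|v-v_*|\,\d\sigma\,\d v_*+\mathsf s+\nu F\min(1,|\log(F/M_z)|^2),
\]
where the minimum is $1$ outside $\Omega$. Let $\mathsf a(z,v)=\min(1,\int\mathsf e/F\,\d t)$, where the integral runs along the line up to depth $N_0$ on each side of $z$. We set $\mathsf a=1$ if $F=0$, or if this stretch reaches $t=0$ or $t=T$.

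\begin{lem}\label{lem:pay}
If $\mathsf a<1$, then $\log F$ oscillates by $O(\sqrt{\mathsf a})$ on the stretch. Moreover $\iint\nu FU\mathsf a\lesssim\DD$.
\end{lem}

\begin{proof}
Since $|\sqrt{Q^+}-\sqrt{\nu F}|^2+\mathsf s\le\mathsf e$, we have
\begin{equation}\label{eq:logF}
|\Tr\log F|\le2\sqrt{\nu\mathsf e/F}+\mathsf e/F .
\end{equation}
This gives the first claim. For the second, stop in each direction when $\int\mathsf e/F$ reaches $1$. Until then $FU$ changes by a bounded factor. Fubini's theorem bounds the integral by $C\iint\mathsf eU$ plus the boundary terms of $\DD$. Finally $\iint\mathsf eU\lesssim\DD$ by Lemma~\ref{lem:dist}(3).
\end{proof}

\subsection{Flat frames}
In a frame $g$ let $Z=Z_g=\{z\in\Omega:|p_z-\log\mu|\le\frac1{20}\}$. On this set $\nu\simeq\la v\ra$. Fix a small $\eta_1$. The frame is \emph{flat} if $B_4$ lies in the time interval, and if all chords of $B_4$ with $|v|\le1$, apart from a set of measure $\eta_1$, satisfy
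\[
\sup|F-\mu|+\int(1+\nu)\1_{Z^c}\,\d t\le\eta_1 .
\]
Since $F\le2\mathsf m$ and $T<\infty$, flat frames lie in a compact set. Passing to a covering torus, we may assume that their balls are embedded.

From now on $g$ runs over a maximal family of flat frames separated by a small absolute distance. The sets $Z_g\cap B$ then have bounded overlap. A point $z\in\Omega$ is \emph{flat} if it is \emph{adjacent} to some $g$, meaning that $z\in B_{1/10}$ and $|p_z-\log\mu|\le\frac1{100}$ in that frame. By maximality, a point is flat whenever its own frame is.

A chord of $B$ is \emph{long} if its length is at least $1/10$. Through each point of $B$, the velocities $|v|\le1$ of long chords have measure bounded below. Let $N^\pm(z,v)$ be the depth of $Z^c$ on the chord after, respectively before, $z$. With $S=\min(Q^++\nu F,e^{-|v|^2/4})$, set
\begin{align*}
a_g&=\int_{B\cap Z}\Big(D+\int e^{-|v|^2}\mathsf a\,\d v\Big)\d z,\\
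b_g&=|B\setminus Z|+\int_{B\cap Z}\int_{\rm long}\Big(\la v\ra^7S\min(1,N^+)+\1_{|v|\le1}\min(1,N^++N^-)\Big)\d v\,\d z .
\end{align*}
Let $m_g=\rho_g^{-2}$ be the unit of mass of the frame, $\ell_g$ its level, and $V_g=V(\ell_g)$. Lemmas~\ref{lem:dist} and~\ref{lem:pay} give $\sum_gm_gU(\ell_g)a_g\lesssim\DD$. The failure of $F$ to be locally uniform is measured by
\[
\BB=\int_{\{z\in\Omega\ \text{not flat}\}}V\dr+\sum_gm_gV_gb_g .
\]
For a chord $I$, put
\[
\mathsf n_0(I)=\min\Big(1,\ |I\setminus Z|+\int_{I\setminus Z}\nu\,\d t\Big),\qquad
\mathsf n(I)=\min\Big(1,\ \mathsf n_0(I)+\int_I\frac{\mathsf e}F\,\d t\Big).
\]
We use the classical identity for the X-ray transform $\mathsf X$ in $\R^4$, with the invariant measure $\la v\ra^{-5}\d x\,\d v$ on lines:
\begin{equation}\label{eq:xray}
\|\mathsf Xf\|_{L^2}^2=c\iint\frac{f(z)f(z')}{|z-z'|^3},\qquad\text{so that}\qquad\|\mathsf X\1_E\|_{L^2}^2\lesssim|E|^{5/4}.
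\end{equation}
Part (4) below follows the energy method for projections \cite{Mattila}.

\begin{lem}\label{lem:local}
In each frame $g$ the following hold.
\begin{enumerate}
\item There is $p_g\in\PP$ with $\int_{B\cap Z}|p_z-p_g(z)|^2\lesssim a_g+b_g$.
\item $|B\setminus Z|\lesssim a_g+b_g^{4/3}$.
\item For chords of $B_{1/2}$, we have $\int_{B_{1/2}\cap Z}\int\nu M_z\mathsf n_0\,\d v\,\d z\lesssim a_g+b_g$, and $\int_{|v|\le A}\mathsf n\,\d x\,\d v\le C_A(a_g+b_g)$.
\item Fix $v$ and $\tau\ge1$. Let $N_\tau$ be the depth of $\{z\in B\setminus Z:\nu(z,v)\le e^\tau\}$ on a line of velocity $v$. Then $\int\min(1,N_\tau)\,\d x\lesssim\la v\ra^2\tau b_g$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1)--(3) we may assume that $a_g+b_g$ is small. A chord with $\mathsf n_0<1$ has depth at most $N_0$. So the integral of $\mathsf n$ over long chords of $B$ with $|v|\le1$ is $O(a_g+b_g)$.

(1) Replace $p_z$ by $\log\mu$ outside $Z$. Let $\mathcal Q$ be the integral of $|p_z(v)-p_{z'}(v)|^2$ over pairs of points on those chords. Comparing both terms with $\log F$ gives $\mathcal Q\lesssim a_g+b_g$. As a quadratic form on $L^2(B;\R^5)$, $\mathcal Q$ is a uniformly positive multiplication operator minus an operator with kernel $O(|z-z'|^{-3})$, which is compact. Its null space is $\PP$, since $\Tr p$ is a polynomial in $v$. This proves (1). Flatness then forces $p_g$ to be close to $\log\mu$ when $\eta_1$ is small.

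(2) Call one of those chords bad if $\mathsf n+\sup|\log F-p_g|$ exceeds a small constant. By (1), bad chords have measure $O(a_g+b_g)$. By \eqref{eq:xray} and Cauchy--Schwarz, the points at which bad directions exceed a small fixed fraction have measure $O((a_g+b_g)^{4/3})$.

At any other point $z\notin Z$, $F$ is close to $\mu$ in most long directions. But either $z\notin\Omega$, or $M_z$ is far from $\mu$. So $\mathsf e/F\gtrsim1$ on a set of good directions of measure bounded below. The integral of $\mathsf e/F$ over good chords is $O(a_g)$.

(3) A line meeting $B_{1/2}$ first crosses a stretch of $B$ of length at least $1/2$. There we have $\la v\ra e^{p_g}\lesssim S$, except where $z\notin Z$ or $F<e^{p_g}/4$. By (1), this exceptional set has $\la v\ra e^{p_g}$-measure $O(a_g+b_g)$. Hence $\int e^{p_g}\mathsf n_0\,\d x\,\d v\lesssim a_g+b_g$. The part where $M_z>2e^{p_g}$ is again bounded by (1). The term $\mathsf e/F$ is bounded by $\mathsf a$ at the points of the first stretch where $N^+\le1$.

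(4) Let $\sigma(z)$ be $\nu(z,v)$, restricted to the given set and stopped at depth $1$ on each line of velocity $v$. Then $\|\sigma\|_{L^1}$ is the quantity to be bounded. We have $\sigma\le e^\tau$, and balls of radius $r$ have $\sigma$-mass $O(\la v\ra r^3)$. Thus $\sigma*|z|^{-3}\lesssim\la v\ra\tau$.

At each $z$, the triangle inequality gives $\nu(z,v_1)\gtrsim\nu(z,v)/\la v\ra$ for all $|v_1|\le1$ outside one small ball. Let $Y$ be the integral of $\sigma$ over the points of a long chord of velocity $v_1$ where this holds. Then $\int Y\gtrsim\|\sigma\|_{L^1}$, and $\int Y^2\lesssim\la v\ra\tau\|\sigma\|_{L^1}$ by \eqref{eq:xray}. Therefore $\int\min(1,Y)\gtrsim\|\sigma\|_{L^1}/(\la v\ra\tau)$. The left side is $O(\la v\ra b_g)$.
\end{proof}

\subsection{Collisions with dense obstacles}

\begin{lem}\label{lem:hits}
For every $\delta'>0$ there is $b_*>0$ such that $\sum_{b_g\le b_*}m_gV_gb_g\le\delta'\BB+C_{\delta'}\DD$.
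\end{lem}

\begin{proof}
Write $v_g$ for the velocity in the frame $g$. For large $A$ let $\tau=e^{\max(A,|v_g|)}$, and let $\omega_g=1+(\ell_g)_+^{1/20}$. Note that $V_g\omega_g^7\lesssim U(\ell_g)$.

\emph{Step 1: reduction.} From the integral in $b_g$ we drop three sets of pairs $(z,v)$:
\begin{itemize}
\item those where the maximal function of $\1_{Z^c}$ along the chord exceeds $1/2$;
\item those with $|v_g|\le1$ and $\mathsf a=1$;
\item those with $|v_g|\le\omega_g$ and $F\le M_z/2$.
\end{itemize}
This costs $C|B\setminus Z|+C\omega_g^7a_g$. Call the remaining pairs \emph{sources}. Follow each source forward, and also backward if $|v_g|\le1$, until the depth of $Z^c$ reaches $c_0$. Let $G_g(z',v)$ be the integral of $S\,\d t$ over the sources that reach $z'$.

Consider the depth accumulated where $\nu\le e^\tau$. For $|v_g|\le A$ it contributes $C_A|B\setminus Z|$. For $|v_g|>A$ it contributes $o_A(1)b_g$, by Lemma~\ref{lem:local}(4). With Lemma~\ref{lem:local}(2) we get
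\[
b_g\le C_A(b_g^{4/3}+\omega_g^7a_g)+o_A(1)b_g+CI_g,\qquad I_g=\int_{B\setminus Z}\int\la v_g\ra^7\nu G_g\1_{\nu>e^\tau}.
\]
We call the collisions counted by $I_g$ \emph{hits}. It suffices to prove
\begin{equation}\label{eq:hits}
\sum_gm_gV_gI_g\le o_A(1)\BB+C_A\DD .
\end{equation}
In the original units we have
\begin{equation}\label{eq:G}
\sum_gG_g\lesssim F .
\end{equation}
Indeed, the depth between a source and a hit is at most $N_0$, and each source belongs to boundedly many frames. Backward sources are covered by Lemma~\ref{lem:pay}. Forward sources are covered by Duhamel's formula, unless $F$ reaches $\mathsf m$ in between. In that case $F(z')\gtrsim\mathsf m$. But then $S\lesssim\nu F(z')$, because flatness and $F\le2\mathsf m$ give $e^{\ell_g}\lesssim\mathsf m\la v_g\ra^8$. The same argument shows that a hit with $|v_g|\le\omega_g$ has level at least $\ell_g-C\omega_g^2$.

\emph{Step 2: a point lies in the balls $B$ of boundedly many frames with a given dyadic density.} Take two such frames and work in the colder one. Let $s$ be the thermal speed of the other plus the modulus of its velocity. Near the common point, consider a cylinder of radius $1/10$ and duration $1/(10s)$. It lies in both balls $B_4$.

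At most points of each time slice, most of the lines of both frames satisfy the flatness condition. At these points $\nu\gtrsim s$ for the velocities of the first frame. If $s$ were large, these points would lie outside $Z$, and the lines of the first frame would have a mean depth $\gtrsim1$ in $Z^c$. This contradicts flatness. So the two frames are at a bounded distance, and the claim follows from separation.

\emph{Step 3: hits far from equilibrium.} At a hit point $z'$ we use the units in which $F(z')$ is normalized. First suppose that $F\la v\ra^6\ge e^{\tau/50}$. If $|v_g|\le\omega_g$, the weight $V_g\la v_g\ra^7$ is at most $CU$ at the level of the hit. If $|v_g|>\omega_g$, it is at most $C\sqrt\tau\lesssim\sqrt{\log(F\la v\ra^6)}$. By \eqref{eq:G} and Lemma~\ref{lem:dist}(2),(3), these hits contribute $O(\DD)$.

\emph{Step 4: the other hits.} Sort them into dyadic classes according to $\rho_g\sim X$, $\theta_g^{3/2}\sim Y$, $\la v\ra\sim2^i$, and $\tau\in[\tau_0,2\tau_0)$. Put $r=e^{\tau_0/25}$. The condition defining a hit gives
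\[
X^3Y\lesssim\beta:=2^{3i}e^{-3\tau_0}.
\]
Let $I(z')$ be the integral of $\nu\sum_gG_g$ over the velocities of one class. Step 2 and \eqref{eq:G} give
\begin{equation}\label{eq:class}
I(z')\lesssim r^2\min\big(2^i\min(X,Y),\,2^{-i}\big).
\end{equation}

Suppose that $z'$ is adjacent to a frame $g'$, and let $I'$ be the chord of the ball of $g'$ through the hit. We claim that $|I'\setminus Z_{g'}|\gtrsim1$. Since $\nu>e^\tau$ in the frame $g$, the sets $Z_g$ and $Z_{g'}$ are disjoint on the line, and $I'$ is much shorter than the chord of $g$. If the source lies outside $I'$, then $Z_{g'}$ has depth at most $c_0$ on one of the two parts into which $z'$ divides $I'$. If the source lies in $I'$, the maximal function condition puts a fixed fraction of $I'$ in $Z_g$. Both cases give the claim.

By \eqref{eq:xray}, the integral of $I$ over the points adjacent to $g'$ is therefore $O(r2^{-i}b_{g'}^{5/4})$. Interpolating with \eqref{eq:class}, it is at most $Cb_{g'}$ times
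\[
r^2\,2^{-3i/5}\min(X,Y)^{1/5}.
\]
This last expression also bounds $I(z')$ at every point. The weight satisfies $V_g\la v_g\ra^7\lesssim V(L)(1+(X/Y)^\alpha)\log^7\tau_0$, and
\[
\sum_{X^3Y\lesssim\beta}\min(X,Y)^{1/5}\big(1+(X/Y)^{1/10}\big)\lesssim\beta^{1/20}.
\]
Since $\frac2{25}<\frac3{20}$, the sum over $i$ and $\tau_0\ge e^A$ is $o_A(1)$. Integrating over the flat points, the other points of $\Omega$, and the complement of $\Omega$, we obtain \eqref{eq:hits}.
\end{proof}

\subsection{Successive collisions}
A \emph{link} from $z\in\Omega$ consists of a velocity $v$ and a point $z'$ on the line, at depth at most $c_0$ from $z$. We give links the measure $\nu FV\,\d z\,\d v\ \nu(z')\,\d t'$. A link is \emph{$K$-tame} if $z'\in Z^K(z)$. Depth that is missing because the line reaches $t=0$ or $t=T$ is counted as not tame.

\begin{lem}\label{lem:tame}
For every $\delta'>0$ there is $K$ such that the links that are not $K$-tame have measure at most $\delta'\BB+C_{\delta'}\DD$.
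\end{lem}

\begin{proof}
\emph{Step 1: reduction.} At cost $O(\DD)$ we discard the links with $\mathsf a=1$, and those with an end outside $\Omega$ or where $|\log(F/M_z)|\ge1$. On the remaining links, exchanging the ends changes the measure by a bounded factor.

Suppose that one end is adjacent to a frame with $b_g\le b_*$. The link is tame unless it ends outside $Z\cap B_{1/2}$. If it leaves $B_{1/2}$, then $\mathsf n_0\gtrsim1$, because $c_0$ is small. So Lemmas~\ref{lem:local}(3) and~\ref{lem:hits} cover these links.

The remaining ends lie in a set $\Omega'$ with $\int_{\Omega'}V\dr\lesssim\BB/b_*$. Discard the links whose speed exceeds a large $A$ in the frame of either end. Constants may now depend on $A$ and $b_*$.

Sort the links dyadically by the value of $F$ and by the thermal speeds at the two ends. In a class, choose units in which $F\simeq1$ and the hotter end has thermal speed $\simeq1$. The colder end has thermal speed $c'\simeq2^{-j}$, and there $\nu\simeq c'^4$. For fixed $j$, each point belongs to boundedly many classes. Let $r=2^{\max(j,j_0)}$ and $s=|t-t'|$. We assume that the cold end comes first, the other case being identical.

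Links with $c's\le r$ and $j\le j_0$ are tame. Those with $c's\le r$ and $j>j_0$ have depth $O(rc'^3)=O(4^{-j})$ as seen from the hot end, so their measure is $O(4^{-j}\BB)$. It remains to treat $c's>r$.

\emph{Step 2: particles that have flown far are dilute.} Call a velocity $v$ at a cold point \emph{alive} at time $s$ if its speed there is at most $A$, and if the segment of duration $s$ has depth at most $c_0$ and $F\simeq1$ on it. Let $G(t,x,v)\le c_0$ be the total depth of the cold points of the class on the line for which $v$ is alive and $c's>r$.

Fix $t$, and let $E$ be the part of $\{G>0\}$ in a product of balls of radii $2r$ in $x$ and $CA$ in $v$. During the preceding time $r$, the lines of $E$ stay in a ball of radius $Cr$ and have $F\simeq1$. A set of velocities of measure $\beta$ on which $F\simeq1$ collides with itself at rate $\gtrsim\beta^{7/3}$. But each of these lines has depth at most $c_0$. By Jensen's inequality, $r^4(|E|/r^3)^{7/3}\lesssim|E|$, that is
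\begin{equation}\label{eq:dilute}
|E|\lesssim r^3\,r^{-3/4}.
\end{equation}

\emph{Step 3: conclusion.} At a cold point, call $(v,s)$ \emph{sparse} if at most a fraction $r^{-1/4}$ of the dyadic cube around $v$, of side in $(\frac r{2s},\frac rs]$, is alive at time $s$. Both the cubes and the alive set decrease with $s$. Consider the maximal cubes that ever become sparse. They show that the velocities that are at some time both alive and sparse have measure $O(r^{-1/4}c'^3)$. So sparse links have measure $O(r^{-1/4}\BB)$.

A cold point $z_1$ contributes to $\int G\,\d v$ at $(t,x)$ through $v=(x-x_1)/s$, with density $\simeq c'^4s^{-3}$. If $(v,s)$ is not sparse, this contribution is at most $Cr^{1/4}$ times its average over the ball of radius $2r$ about $x$. By \eqref{eq:dilute}, the non-sparse part of $\int G\,\d v$ at a hot end is $O(r^{-1/2})$. So these links have measure $O(r^{-1/2}\BB)$. We sum over $j$ and take $j_0$ large.
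\end{proof}

\subsection{Typical points}
For $p\in\PP$, let $\mathcal O$ be the set of $z$ where $e^p$ is a Maxwellian. We say that $F_n\to e^p$ \emph{along lines} if the following holds on every compact subset of $\mathcal O$. There are sets $Y_n\subset\Omega$ with $\sup_{Y_n}|p_z-p(z)|+\int_{Y_n}D\to0$, such that
\begin{equation}\label{eq:along}
\sup|\log F_n-p|+\int\Big((1+\nu)\1_{Y_n^c}+\frac{\mathsf e}{F_n}\Big)\d t\to0
\end{equation}
locally in measure on the space of lines.

\begin{prop}\label{prop:blow}
Consider a sequence of solutions with $\DD_n/\BB_n\to0$, and sets $E_n\subset\Omega$ with $\int_{E_n}V\dr\ge c\BB_n$. Along a subsequence there are $z_n\in E_n$ and $p\in\PP$ such that $F_n\to e^p$ along lines in the frame of $z_n$. Moreover $p(0)=\log\mu$, and the jet at the origin satisfies $|\xi|\le K(c)$ and $H^2+k\le0$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of $z_n$.} By Fubini's theorem, integration over $Z^j(z)$ in the frame of $z$ is a bounded operator on $L^1(V\d\mathsf r)$. We apply Markov's inequality to Lemma~\ref{lem:pay}, and to Lemma~\ref{lem:tame} with $\delta'=4^{-i}$. This gives $z_n\in E_n$ with the following two properties, both at $z_n$ and after integration over each $Z^j(z_n)$.
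\begin{itemize}
\item $D$ tends to zero, and so does $\int\nu F\mathsf a\,\d v$ over bounded velocities.
\item The upper limit of the measure of links that are not $K$-tame tends to zero as $K\to\infty$, at a rate depending only on $c$ and $j$.
\end{itemize}
So most links from these points are tame and satisfy $p_z(v)-p_{z'}(v)=o(1)$.

\emph{Step 2: construction of $p$.} The ends of such links from the origin, with $|v|\le1$, form a set $A_n\subset Z^K$ of measure bounded below. Such links from $A_n$ form a set of pairs $(z,z')$, which we call edges, of measure bounded below. On an edge $v=(x-x')/(t-t')$. The function $\Psi_z=(t-t')^2p_z(v)$ is a quadratic polynomial in $z'$, and $\Psi'_{z'}=(t-t')^2p_{z'}(v)$ is a quadratic polynomial in $z$. Their coefficients are bounded, and they agree on edges up to $o(1)$.

By Fubini's theorem, we can choose $15$ points $z_i$ that are uniformly unisolvent for quadratic polynomials, and whose common neighbours form a set $A_n'$ of measure bounded below. Lagrange interpolation of the $\Psi_{z_i}$ gives a bounded polynomial $\Psi(z,z')$ with $\Psi'_{z'}=\Psi(\cdot,z')+o(1)$ for $z'\in A_n'$. We may assume that every $z'$ has a set of neighbours of measure bounded below. Then the points with many neighbours in $A_n'$ form a set $A_n''\subset A_n$ of measure bounded below, and $\Psi_z=\Psi(z,\cdot)+o(1)$ there.

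Pass to a limit $\Psi$. Being of the form $(t-t')^2p(z,v)$ is a polynomial condition in $z$, so it holds for all $z$. Likewise $\Psi=(t-t')^2p'(z',v)$. Letting $z'\to z$ gives $p'=p$, hence $p\in\PP$. Its size depends only on $c$. The links from the origin to $A_n''$ give $p(0)=\log\mu$.

\emph{Step 3: propagation.} Take points where $p_z=p(z)+o(1)$. Most links from them satisfy $p_{z'}(v)=p(z',v)+o(1)$. If $p_{z'}-p(z')$ is not small, this holds only for a set of $v$ of measure $o(1)$. So most links end at points of the same kind.

Iterating, we find sets $Y_n\supset A_n''$ on which $p_z-p(z)\to0$, with the following property. On most lines through $Y_n$, up to any fixed depth, $Y_n^c$ has depth $o(1)$, $\int\mathsf e/F\to0$ and $\log F_n-p\to0$.

Take a component of $\mathcal O$ containing a fixed portion of $A_n''$, and a large compact subset of it. There $\nu/\la v\ra$ is bounded on $Y_n$, so these stretches cross the whole compact set. Let $\beta(z)$ be the measure of their velocities through $z$, within a fixed ball. Then $\nu\gtrsim\beta^{4/3}$, so $\int_{Y_n^c}\beta^{7/3}\to0$. Since most pairs in $Y_n\times Y_n^c$ lie on such lines, $|Y_n^c|\to0$. This proves \eqref{eq:along} on that component.

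Suppose that $1/\theta$ is strictly convex. Then the component is unbounded in time, with $\theta\simeq t^{-2}$. Along a line $\nabla_vp=(u-v)/\theta$ is affine and $p$ is constant. So $|v-u|^2/\theta$ and $\ell$ stay bounded, and the collision frequency of $e^p$ is $O(t^{-4})$. Half-lines then have finite depth. But we showed that arbitrarily large depths are reached in $Y_n$ within a bounded distance. Hence $1/\theta$ is concave. So $\mathcal O$ is connected, and $H^2+k\le0$ by \eqref{eq:jet}.
\end{proof}

\section{Propagation of higher integrability}\label{sec:bound}

\subsection{A vector field with positive divergence}
Put $\mathsf q=H^2+|\omega|^2+k^2+|\zeta|^4$.

\begin{lem}\label{lem:field}
For $K\ge1$ there are $\epsilon_*\in(0,\delta)$ and $f_0,f_1\in C_c^\infty(\R^8)$ with the following properties. We have $f_1\ge0$, and $f_0=3H+\epsilon_*Hk$, $f_1=1-\frac14\epsilon_*|\zeta|^2$ for $|\xi|\le1$. Along each exact Maxwellian, the field $\mathcal J=\rho\,(f_0,\ f_0u+f_1\sqrt\theta\,\zeta)$ satisfies
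\[
\Div_{t,x}\mathcal J\ge\rho^2\sqrt\theta\,\big(c\,\mathsf q\,\1_{|\xi|\le K}-C\,\1_{|\xi|\ge1}(H^2+k)_+\big).
\]
\end{lem}

\begin{proof}
In the frame of a point the divergence is $D_tf_0+f_1(2|\omega|^2-3k)+\zeta\cdot\nabla f_1$. Let $\Sigma=|\zeta|^2+2|\omega|^2-2k$. By \eqref{eq:jet}, taking into account the variation of the frame, the jet satisfies
\begin{gather*}
D_tH=k+3H^2,\qquad D_tk=4Hk,\qquad D_t\Sigma=4H\Sigma,\\
\zeta\cdot\nabla|\zeta|^2=-2|\zeta|^4-2k|\zeta|^2+2|\omega\wedge\zeta|^2,\qquad
\zeta\cdot\nabla\Sigma\le-|\zeta|^2(\Sigma+|\zeta|^2).
\end{gather*}
Let $\varphi(\Sigma)$ equal $1$ for $\Sigma\le10$, and then have negative derivative until it vanishes at some large value, with $\Sigma|\varphi'|\le1/16$. Take first $(f_0,f_1)=(3H\varphi^2,\varphi)$. For $\Sigma\le10$ the divergence is $9H^2+2|\omega|^2$. On $\{k\le-H^2\}$ it is at least
\[
\tfrac{15}2\varphi^2H^2+\tfrac32|k|\varphi(1-\varphi)+2\varphi|\omega|^2+|\varphi'||\zeta|^4,
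\]
which is positive where $0<\varphi<1$. Next, the pair $(Hk,-\frac14|\zeta|^2)$ has divergence
\[
k^2+\tfrac54k|\zeta|^2+\tfrac12|\zeta|^4+O(H^2+|\omega|^2)
\]
on bounded sets. The quadratic form in $(k,|\zeta|^2)$ is positive definite. We add $\epsilon_*$ times this pair, cut off between $\Sigma=11$ and $\Sigma=12$. We then multiply by a cutoff equal to $1$ near the unit ball and near the bounded set $\{k\le-H^2,\ \varphi>0\}$. The inequality follows by compactness and Lipschitz continuity.
\end{proof}

We fix this field for $K=K_1:=K(1/4)+1$, with $K(\cdot)$ as in Proposition~\ref{prop:blow}. Let its support lie in $\{|\xi|<K_2\}$.

\subsection{Smooth fluid variables}
Consider pairs $(z,p)$ with $p\in\PP$ and $|\xi|\le K_2+1$, each in its own frame. Fix a small $r_1$ such that $|p-\log\mu|\le\delta$ on $B_{2r_1}$. Let
\[
d^2=\int_{B_{r_1}}\min(1,|p_{z'}-p(z')|^2)\,\d z',
\]
where the minimum is $1$ outside $\Omega$. Let $\tilde d^2$ be the same integral with a smoothed minimum and a smooth weight $\varphi$ that is positive exactly on $B_{r_1}$. Let $\vartheta$ be a smooth compactly supported map of $\R^5$ equal to the identity near $0$. For a small $\eta_2$, let $\Sh$ be the set of pairs with $|\xi|<K_2$, $\tilde d<\eta_2$, and
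\begin{equation}\label{eq:fit}
\int_\Omega\varphi(z')\,\vartheta\big(p_{z'}-p(z')\big)\cdot\tilde p(z')\,\d z'=0\qquad\text{for all }\tilde p\in\PP .
\end{equation}
In the original variables the integrand is smooth in $(z,p)$. The derivative of \eqref{eq:fit} in $p$ is a fixed invertible matrix plus $O(d)$, and its derivative in $z$ is $O(d)$. The implicit function theorem gives three facts.
\begin{itemize}
\item $\Sh$ is locally a smooth graph $z\mapsto p^z$, with $|\nabla p^z|\lesssim d$.
\item Near any $\tilde p$ with small error $d(z,\tilde p)$, equation \eqref{eq:fit} has exactly one solution, and it is within $Cd(z,\tilde p)$ of $\tilde p$.
\item Above each $z$ there are boundedly many points of $\Sh$ with comparable Maxwellians.
\end{itemize}
We write $M=e^{p^z(z)}$. This defines $\rho,u,\theta,\ell,\xi$ and $\d\mathsf r$ on $\Sh$. Their first derivatives are those of an exact Maxwellian up to $O(d)$.

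Let $\chi_d$ be a smooth cutoff equal to $1$ for $\tilde d\le\eta_2/2$ and to $0$ for $\tilde d\ge3\eta_2/4$. Then $|\nabla\chi_d|\lesssim d^2$. Let $\chi$ be $\chi_d$ times a cutoff in $\xi$ equal to $1$ for $|\xi|\le\frac12$ and to $0$ for $|\xi|\ge1$. As for flat frames, $\chi$ and $\chi_d\mathcal J$ have compact support in $\Sh$, and we may assume that the balls are embedded.

Call $(z,p)\in\Sh$ \emph{good} if $z\in\Omega$ and $|p_z-p(z)|\le\delta$. There is at most one good point above each $z$. Let $\widehat\chi$ be $\chi$ restricted to good points. Set
\[
\mathcal X=\int_\Sh\chi V'|\zeta|^2\dr,\qquad \mathcal N=\BB+\mathcal X+\int_\Sh\chi V\mathsf q\dr .
\]
A quantity is \emph{negligible} if it is at most $\delta'\mathcal N+C_{\delta'}\DD$ for every $\delta'>0$. We denote such quantities by $\mathcal R$.

In the frame of $(z,p)\in\Sh$, let $Z=\{z'\in\Omega:|p_{z'}-p(z')|\le\delta/2\}$. Define $N^+$ and $\mathsf n$ with this $Z$ and the chords of $B_{r_1}$. For a fixed $A$, the \emph{local error} is the bounded quantity
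\[
\mathcal E=d^2+\int_{|v|\le A}\mathsf n\,\d x\,\d v+\int_{B_{r_1}\cap Z}\Big(D+\int\la v\ra^7\min(Q^++\nu F,e^{-|v|^2/3})\min(1,N^+)\,\d v\Big).
\]

\begin{lem}\label{lem:error}
The integral $\int_\Sh V\big(\mathcal E+\1_{|\xi|\ge1/4}(H^2+k)_+\big)\dr$ is negligible. Moreover
\[
\int_\Sh V\1_{|\xi|\ge1/4}\dr+\int_\Omega(1-\widehat\chi)V\dr\lesssim\BB+\DD,\qquad
\BB\lesssim\int_\Sh\chi_dV\mathsf q\,\1_{|\xi|\le K_1}\dr+\DD .
\]
\end{lem}

\begin{proof}
If a quantity bounded by $C(\BB+\DD)$ is not negligible, there is a sequence of solutions with $\DD_n/\BB_n\to0$ along which it is at least $c\BB_n$. This allows us to apply Proposition~\ref{prop:blow}.

\emph{Step 1: $\sum_gm_gV_gb_g$ is negligible.} Otherwise, by Lemma~\ref{lem:hits}, we may take for $E_n$ the union of the sets $Z_g\cap B$ with $b_g>b_*$. In the frame $g$ corresponding to $z_n$, flatness forces the limit $p$ to be close to $\log\mu$. Then \eqref{eq:along} and dominated convergence give $b_g\to0$, a contradiction.

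\emph{Step 2: points of $\Sh$ near a flat frame.} Suppose that $Z\cap B_{r_1}$ contains a point adjacent to $g$. Then $B_{r_1}$ lies in the ball $B_{1/2}$ of $g$. If $a_g+b_g$ is small, Lemma~\ref{lem:local}(1) gives $|p-p_g|^2+d^2\lesssim a_g+b_g$, and $|\xi|<1/4$ because $\eta_1$ is small. With Lemma~\ref{lem:local}(3), we obtain in all cases $\mathcal E+\1_{|\xi|\ge1/4}\lesssim a_g+b_g$. By Step 1 these points contribute a negligible amount.

In the same way, the points adjacent to $g$ where $\widehat\chi\ne1$ have measure $O(a_g+b_g)$. This bounds the integral of $1-\widehat\chi$.

\emph{Step 3: the other points of $\Sh$.} By Fubini's theorem they have $V\d\mathsf r$-measure $O(\BB)$. Suppose that those with $\mathcal E+(H^2+k)_+\ge\delta'$ have measure at least $c\BB_n$. For each of them, take the points of $Z\cap B_{r_1/2}$ at which the maximal function of the integrand of $d^2$ is at most $Cd$. Apply Proposition~\ref{prop:blow} to the union of these sets, and call the limit $p_\infty$.

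Consider the largest ball about $z_n$ of radius at most $r_1/2$ contained in $\mathcal O$. The polynomial $p_\infty-p$ is small in measure on it, hence small on the doubled ball. So the radius is $r_1/2$, and $p_\infty$ is close to $p$. Now $d(z,p_\infty)\to0$, so $p\to p_\infty$. Then $\mathcal E+(H^2+k)_+\to0$, a contradiction.

\emph{Step 4: the bound on $\BB$.} Apply Proposition~\ref{prop:blow} with $c=1/4$ to sets of points that are not flat. The limit jet satisfies $\sigma_1\le|\xi|\le K_1-1$ for a fixed $\sigma_1>0$, since otherwise the frame of $z_n$ would be flat. So for large $n$ there is a good point above $z_n$ with $\chi_d=1$ and $\sigma_1/2\le|\xi|\le K_1$. Hence the non-flat points without this property have measure at most $\BB/4+C\DD$. We conclude with Step 1.
\end{proof}

On $\Sh$ we define $G,\bar F,h,\gamma$ with the reference $M$. Since $\|h\|_\nu^2\lesssim D+|p_z-p(z)|^2$ at good points, the integral $\int\chi V\|h\|_\nu^2\dr$ is negligible.

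\begin{lem}\label{lem:transport}
Let $\phi(\ell,\xi,v)$ be given in the frame of each point of $\Sh$. Assume that $|\phi|+|\nabla_{\ell,\xi}\phi|+\la v\ra|\nabla_v\phi|\lesssim V\la v\ra^4$, and that $\phi\ge0$ outside a fixed ball. Then
\[
\int_\Sh\widehat\chi\int\phi\,\gamma\,Q(\bar F)\,\d v\dr\le\int_\Sh\chi\int(\phi\,\Tr M-Mh\,\Tr\phi)\,\d v\dr+\mathcal R .
\]
\end{lem}

\begin{proof}
Let $\beta(G)=\int_0^G\gamma$ and $f=M\beta(G)$. Then $\gamma F\le f\lesssim\bar F$, and
\begin{equation}\label{eq:f}
\Tr f=\gamma\Tr F+(\beta-G\gamma)\Tr M .
\end{equation}
Test this against $\chi\phi$. We use $\beta=\beta(1)+h+O(h^2)$, $G\gamma=1+O(h)$ and $\Tr M=O(d\la v\ra^3M)$. Also $|\Tr\phi|\lesssim V(|\xi|+d)\la v\ra^5$, and $\int\la v\ra^5h^2M\lesssim\|h\|_\nu^{3/2}$. We find that $\iint\chi\phi\gamma\Tr F$ equals the integral on the right side of the lemma, up to an error of density
\[
CV\big(\chi d\|h\|_\nu+\chi|\xi|\|h\|_\nu^{3/2}+|\nabla\chi|\|h\|_\nu\big).
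\]
This is negligible by Young's inequality, Lemma~\ref{lem:error} and $|\xi|^4\lesssim\mathsf q$.

It remains to bound $\iint\chi\phi\gamma\Tr F$ from below. Split $\chi\phi$ by a partition of unity into pieces $\phi_i$ supported in balls of a small fixed radius. Split it also in velocity, so that each piece is either supported in $|v|\le A$, or nonnegative and supported in $|v|\ge A/2$. We show that $\iint\phi_i\gamma\Tr F$ is at least the integral of $\phi_i\gamma Q(\bar F)$ over good points, minus $CV\mathcal E$. At good points, replacing $F$ by $\bar F$ in the loss term, or in the gain term for $|v|\le A$, costs $CV\int\la v\ra F^\sharp\lesssim V(D+|p_z-p(z)|^2)$.

Consider a piece with $|v|\le A$. On a line with $\mathsf n=1$, both integrals are $O(V)$, by \eqref{eq:f}. On a line with $\mathsf n<1$, the sink and the points that are not good contribute $O(V\mathsf n)$, by \eqref{eq:logF}.

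Consider a nonnegative piece. The sink does not act on it for large $A$, because $\gamma\mathsf s\ne0$ requires $\mathsf m\le100M$, whereas $e^\ell\lesssim\mathsf m\la v\ra^8$. Let $N$ be the depth of the points ahead in the ball that are not good, and let $y=e^{-N}$. Testing \eqref{eq:f} against $\phi_i$ and against $y\phi_i$ gives
\[
\iint\phi_i\gamma\Tr F\ge\iint y\phi_i\big(\gamma Q(F)+\nu f\1_{\text{not good}}\big)-CV\iint(1-y)\la v\ra^7\bar F .
\]
At points that are not good, the first integrand is nonnegative, since $\gamma F\le f$. At good points, use $yQ^+(F)\ge Q^+(\bar F)-(1-y)Q^+(\bar F)$. As $1-y\le\min(1,N^+)$, all the errors are $O(V\mathcal E)$.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:main}
For every $\eps>0$, every $L\in\R$ and every truncated solution,
\begin{multline*}
\iint F\psi(\log F-L)\Big|_{t=T}\le C_q\Big(\iint F\psi(\log F-L)\Big|_{t=0}+\frac1\eps\int\De\,\d z\\
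+\iint\mathsf s\,\d v\,\d z+\iint F\min\big(1,(e^{-L}F)^\alpha\big)\Big|_{t=T}\Big).
\end{multline*}
\end{prop}

\begin{proof}
Replacing $F$ by $e^{-L}F(\eps e^{-L}t,\eps e^{-L}x,v)$, we may assume that $\eps=1$ and $L=0$. Let $J$ be computed with the reference $M_z$, and put
\[
\mathcal Y=\int\widehat\chi\,\frac{V^2}{V'}|J|^2\dr,\qquad \mathcal Z=\int\widehat\chi\,\frac{V^2}{V'}D\dr,
\]
with $D$ in the units of the frame. Then $\mathcal Y\lesssim\mathcal Z$. By Lemma~\ref{lem:w}(3), passing between the references $M$ and $M_z$ at good points produces negligible errors.

\emph{Step 1: the divergence identity.} For any smooth $u$, the field $\mathcal V=(\Div u,\ u\Div u-D_tu)$ satisfies
\[
\Div_{t,x}\mathcal V=(\Div u)^2-\operatorname{tr}(\nabla u)^2 .
\]
On $\Sh$, in the frame of a point, $\nabla u=HI+\omega\wedge{}+O(d)$ and $D_tu=-\zeta+O(d)$. Also $D_t\theta=-2H+O(d)$ and $\nabla\ell=\zeta+O(d)$, while $\nabla\theta$ and $D_t\ell$ are $O(d)$. Hence
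\begin{multline*}
\Div_{t,x}\big(V\theta^{-1/2}\mathcal V\big)=V(9H^2+2|\omega|^2)+V'|\zeta|^2-\tfrac12V\zeta\cdot\nabla\theta\\
+O\big(Vd(\sqrt{\mathsf q}+d)+V'd|\zeta|\big).
\end{multline*}
Let $\mathcal J_0$ be the field of Lemma~\ref{lem:field} with $(f_0,f_1)=(3H,1)$. Both $\theta^{-1/2}\mathcal V-\mathcal J_0$ and its divergence are $O(d)$. We integrate over $\Sh$ the divergence of
\[
\chi_dV\mathcal J+\chi V(\theta^{-1/2}\mathcal V-\mathcal J_0).
\]
Where $\chi=1$ we use the formula above. There the divergence of $V(\mathcal J-\mathcal J_0)$ differs from its value on the exact Maxwellian by $O(Vd\sqrt{\mathsf q})$. Elsewhere the error is $O(V(d^2+d\1_{|\xi|\ge1/2}))$. Lemmas~\ref{lem:field} and~\ref{lem:error} give
\begin{equation}\label{eq:ray}
c\Big(\BB+\int\chi V\mathsf q\dr\Big)+(1-\delta)\mathcal X\le\frac12\int\chi V\zeta\cdot\nabla\theta\dr+\mathcal R .
\end{equation}

\emph{Step 2: Fourier's law.} Take a smooth compactly supported field $\widehat{\mathsf B}=v\varphi(|v|)$, orthogonal to $v$, with $\la\widehat{\mathsf B}_i,\mathsf B_j\ra=\delta_{ij}$ and $\|\widehat{\mathsf B}-\LL^{-1}\mathsf B/\kappa\|_\nu\le\delta'$. Apply Lemma~\ref{lem:transport} to $\phi=-V\zeta\cdot\widehat{\mathsf B}$. Then
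\[
\int\phi\,\Tr M=-V\zeta\cdot\nabla\theta,\qquad \Tr\phi=O(V(\sqrt{\mathsf q}+d)),
\]
and $\int\phi\gamma Q(\bar F)=V\zeta\cdot\la h,\LL\widehat{\mathsf B}\ra+O(V\|h\|_\nu^2)$. With the reference $M_z$ we have $\la h,\LL\widehat{\mathsf B}\ra=J/\kappa+O(\delta'\sqrt D)$. So the right side of \eqref{eq:ray} is at most
\[
\frac1{2\kappa}\sqrt{\mathcal X\mathcal Y}+C\delta'\sqrt{\mathcal X\mathcal Z}+\mathcal R .
\]
Since $\mathcal N<\infty$, it follows that $\mathcal N\lesssim\mathcal Z+\DD$. It also follows that, for every $\delta'>0$,
\begin{equation}\label{eq:sharp}
\sqrt{\mathcal X\mathcal Y}\le\frac{\mathcal Y}{2\kappa(1-\delta)}+\delta'\mathcal Z+C_{\delta'}\DD .
\end{equation}
For $V=V_1$ we have $\mathcal Z\lesssim\DD$ by \eqref{eq:weights}. Hence $\BB\lesssim\DD$ for this weight, and Lemmas~\ref{lem:error} and~\ref{lem:dist}(3) give
\begin{equation}\label{eq:rest}
\int(1-\widehat\chi)R_{V_1}\,\d z\lesssim\DD .
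\end{equation}

\emph{Step 3: the entropy balance.} Now take $V=\psi''$, so that $\mathcal Z\lesssim\int D_W\,\d z$. Apply Lemma~\ref{lem:transport} to $\phi=w^\perp$. We have $\int w^\perp\Tr M=0$, because $w^\perp$ is radial and orthogonal to the collision invariants. Both $\Tr\ell$ and $\Tr\eta$ equal $\zeta\cdot v+O(d\la v\ra^3)$. So Lemma~\ref{lem:w}(1) gives $\Tr w^\perp=V\zeta\cdot\mathsf B+O((V'|\zeta|+Vd)\la v\ra^5)$. By Lemma~\ref{lem:w}(2),
\[
\int\widehat\chi\Lambda\dr\le-\int\widehat\chi V\zeta\cdot J\dr+\mathcal R\le\sqrt{\mathcal X\mathcal Y}+\mathcal R .
\]
Bound $\widehat\chi P$ by Lemma~\ref{lem:fine}, and $(1-\widehat\chi)P$ by Lemma~\ref{lem:crude} and \eqref{eq:rest}. Using \eqref{eq:weights}, we obtain
\[
\int P\,\d z\le\sqrt{\mathcal X\mathcal Y}-(1-C\delta)\frac{q-2}{q-1}\,\frac{\mathcal Y}\kappa-c\int D_W\,\d z+\mathcal R .
\]
We chose $\delta$ so small that $(1-C\delta)\frac{q-2}{q-1}>\frac1{2(1-\delta)}$, which is possible since $q>3$. Then \eqref{eq:sharp} with small $\delta'$ gives $\int P\,\d z\le-\frac c2\int D_W\,\d z+C\DD$.

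Let $\Phi(F)=\int_0^F\psi(\log s)\,\d s\simeq F\psi(\log F)$. The equation yields
\[
\iint\Phi(F(T))+\iint\mathsf s\,\psi+\frac c2\int D_W\le\iint\Phi(F(0))+C\DD .
\]
Finally $U\le\delta'\min(W,\psi)+C_{\delta'}\min(1,e^{\alpha\ell})$. This lets us absorb the high levels in $\DD$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:bound}}
Carleman's representation gives $Q^+(\la v\ra^{-8})\lesssim\la v\ra^{-7}$. Take $\mathsf s=Cn\eps^{-1}\la v\ra(F-\mathsf m)_+$ with $C$ large. Then $2\mathsf m$ is an upper barrier. If $|v-v_*|$ is replaced by $\min(|v-v_*|,j)$, the equation is solved globally by contraction in $L^\infty(\la v\ra^8)$. As $j\to\infty$, the functions $\nu$ and $Q^+$ are strongly compact by velocity averaging \cite{Lions}. So the solutions converge strongly to a truncated solution $F_n$.

For large $n$ we have $\mathsf m\ge\mu$, and
\begin{equation}\label{eq:H}
\HH(F_n(t)|\mu)+\frac1\eps\int_0^t\!\!\int\De+\int_0^t\!\!\iint\mathsf s\log\frac{F_n}\mu\le\HH(F_0|\mu).
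\end{equation}
Thus $\|\mathsf s\|_{L^1}=O(1/\log n)$. By the stability theorem of DiPerna and Lions \cite{DL}, solutions with bounded mass, energy, entropy and entropy production converge, along a subsequence and weakly in $L^1$ at each time, to a renormalized solution. Its proof is unchanged by a source that tends to zero in $L^1$. This gives existence. The estimate follows from Proposition~\ref{prop:main} with $L=0$, from \eqref{eq:H}, and from weak lower semicontinuity.\qed

\section{Hydrodynamic limits}\label{sec:limit}

In both proofs it suffices to consider truncated solutions, with $n$ arbitrarily large for each $\eps$. The conclusions pass to admissible solutions by weak convergence and convexity.

\subsection{Proof of Theorem~\ref{theo:euler}}
Take $n$ so large that $\mathsf m\ge eM$. Truncating the datum then decreases $\HH(\cdot|M(0))$. Put $c=v-u$, $\mathsf h=F\log(F/M)-F+M$ and $\bar{\mathsf h}=\int\mathsf h\,\d v$. Let $\ell$ be the level of $M$. By \eqref{eq:E},
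\[
\theta\,\Tr\log M=\big(c\otimes c-\tfrac13|c|^2I\big):\nabla u+\Big(\frac{|c|^2}{2\theta}-\frac52\Big)c\cdot\nabla\theta .
\]
We compute $\Tr(\theta\mathsf h)$. The cubic term in this formula cancels the cubic term in $\mathsf h\,c\cdot\nabla\theta$. Define
\[
y(t)=\int\theta\bar{\mathsf h}\,\d x+\int_0^t\!\!\int\theta\Big(\frac\De\eps+\int\mathsf s\,\d v\Big).
\]
Since $\log(F/M)\ge1$ where $\mathsf s\ne0$, we obtain
\begin{equation}\label{eq:y}
y(t)\le y(0)+C\int_0^t\!\!\int(\bar{\mathsf h}+|\mathsf j(F)|),
\end{equation}
where
\[
\mathsf j(F)=\int F\,\Big(c\otimes c-\tfrac13|c|^2I,\ \ c\,(\log F-\ell+\tfrac32)\Big)\d v .
\]
We claim that for all $L\ge1$ and $\delta'>0$,
\begin{equation}\label{eq:flux}
|\mathsf j(F)|\le C\sqrt L\,\bar{\mathsf h}+C\int F(\log F-L)_+^2\,\d v+\delta'+C_{L,\delta'}D .
\end{equation}
Indeed, the integrand of $\mathsf j$ is at most
\begin{equation}\label{eq:point}
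C\sqrt L\,F(\la c\ra^2+\log_+F)+F(\log F-L)_+^2+Ce^{-|c|/4},
\end{equation}
and $F(\la c\ra^2+\log_+F)\lesssim\mathsf h$ where $F\ge C\sqrt M$. This proves \eqref{eq:flux} unless $\bar{\mathsf h}+D$ is below a small constant independent of $L$ and $\delta'$.

In that case let $M'$ be the Maxwellian of Lemma~\ref{lem:dist}. The function $\mathsf j$ vanishes to second order at $M$ among Maxwellians, so $|\mathsf j(M')|\lesssim\bar{\mathsf h}+D$. On $\{|c|\le A,\ F\le A\}$, the integrals for $F$ and $M'$ differ by at most $\delta'/2+C_{A,\delta'}D$. On the complement, \eqref{eq:point} bounds them by the first two terms of \eqref{eq:flux} plus $\sqrt L\,o_A(1)$. Taking $A$ large proves the claim.

Now use Proposition~\ref{prop:main} on $[0,t]$, with an exponent $q'\in(3,q)$. We have $\iint F\1_{F\ge C}\lesssim y$. So H\"older's inequality and \eqref{eq:data} bound the initial term by $Ce^{-\alpha L}+o(1)$ as $\eps\to0$. The other terms are at most $C(y(t)+e^{-\alpha L})$. Hence
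\[
\iint F(\log F-L)_+^2\le C\big(y(t)+e^{-\alpha L}\big)+o(1).
\]
Also $\int_0^t\!\int D\le C\eps\,y(t)$. Inserting these bounds in \eqref{eq:y} and \eqref{eq:flux}, Gr\"onwall's lemma gives
\[
\limsup_{\eps\to0}\ \sup_{t\le T}y(t)\le Ce^{C\sqrt L\,T}\big(e^{-\alpha L}+\delta'\big).
\]
We let $\delta'\to0$ and then $L\to\infty$.\qed

\subsection{Proof of Theorem~\ref{theo:acoustic}}
Take $M=\mu$ in the definition of $\mathsf h$. By \eqref{eq:H}, the relative entropy is $O(\delta_\eps^2)$ and the entropy production is $o(\delta_\eps^2)$. Under these two bounds, $f^\eps$ is weakly compact in $L^1_{\rm loc}(\d t;L^1(\la v\ra^2\mu\,\d v\,\d x))$. Moreover each limit $f$ belongs to $L^\infty_tL^2(\mu)$ and is a collision invariant in $v$, see \cite{BGL,GL}. The sink contributes $O(\delta_\eps^2)$ to the local balances of mass and momentum. These balances therefore give the first two equations of \eqref{eq:A}.

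For the third we use the local balance of entropy, whose source is also $O(\delta_\eps^2)$. Let
\[
\Upsilon=F\log F-\mu\log\mu=\mathsf h+(1+\log\mu)(F-\mu).
\]
Then $\delta_\eps^{-1}\int\Upsilon\,\d v\to\int(1+\log\mu)f\mu\,\d v$. The flux converges in the same way on $\{|v|\le A\}$. It remains to bound the integral of $|v\Upsilon|$ over $\{|v|>A\}$.

Where $F\le e^{-|v|}$ and $|v|\le\delta_\eps^{-1/4}$, we use $|v\Upsilon|\lesssim|v|^3(\mathsf h+\sqrt{\mu\mathsf h})$. This gives $\delta_\eps\,o_A(1)+O(\delta_\eps^{5/4})$. Where $F\le e^{-|v|}$ and $|v|>\delta_\eps^{-1/4}$, the integral is exponentially small. Where $F>e^{-|v|}$, we have $F|v|^2\lesssim\mathsf h$, so this set carries mass $O(\delta_\eps^2)$. On it,
\[
\iint|v\Upsilon|\lesssim\delta_\eps^2+\delta_\eps\Big(\iint F\log_+^2F\Big)^{1/2}=o(\delta_\eps),
\]
by H\"older's inequality and Theorem~\ref{theo:bound}. So the conservation law for $1+\log\mu$ holds in the limit, with its initial datum. Together with the conservation of mass, it is the third equation of \eqref{eq:A}. The solution of \eqref{eq:A} is unique, so the whole family converges.\qed

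\end{document}
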